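# Local operators on the universal cover and on random lifts of a graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angel, Friedman and Hoory showed that a symmetric local operator on the universal cover of a finite graph is invertible exactly when it has a decaying "ratio system." We extend their criterion to all local operators, with matrix coefficients and no symmetry, and we give a complementary certificate for the points of the spectrum.

From this certificate we compute the density of the Brown measure, and we show that the support of this measure is the whole spectrum. We then prove that the eigenvalue distribution on a random lift converges to the Brown measure, and that the new eigenvalues converge to the spectrum in Hausdorff distance. For the non-backtracking operator this proves a conjecture of Angel, Friedman and Hoory. The same conclusions hold for every matrix polynomial in independent random permutations and their inverses.

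## 1. Introduction

Let $H$ be a finite connected graph containing a cycle, let $T$ be its universal cover, and let $H_n$ be a uniformly random $n$-lift of $H$. An operator on $H$ that couples only neighbouring vertices lifts to both $T$ and $H_n$. This paper describes its spectrum on $T$, and shows that the same description governs its eigenvalues on $H_n$. Precise statements are in Section 1.2.

The main theorem of Angel, Friedman and Hoory [AFH] concerns scalar symmetric operators. It says that the lift to $T$ is invertible if and only if a finite system of equations has a solution with decay rate $\alpha<1$. They asked what happens without symmetry, and how to construct approximate eigenfunctions at a general point of the spectrum. We answer both questions.

The answer to the second is a finite object, which we call a *balanced sheaf*. It also controls the operator on random lifts, and leads to the following result, conjectured in [AFH, Sections 1 and 10].

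**Theorem 1.1.** *There is a probability measure $\mu$, whose support is exactly the non-backtracking spectrum of $T$, such that the empirical distribution of the non-backtracking eigenvalues of $H_n$ converges weakly to $\mu$ in probability. The new non-backtracking spectrum of $H_n$ converges to that of $T$ in Hausdorff distance, in probability.*

### 1.1. Motivation

*Random lifts.* Bordenave and Collins [BC] proved that independent random permutations converge strongly. It follows that the new eigenvalues of a lift stay close to the spectrum on $T$. For a non-normal operator this does not show that they fill the spectrum, or that they have a limiting distribution. McKenzie [Mc] has proved an Alon–Boppana type lower bound for the non-backtracking operator. When $H$ is regular, Theorem 1.1 reduces to known facts about the adjacency matrix.

*Non-Hermitian random matrices.* The usual obstacle to a limiting law is the least singular value. He and Huang [HH] overcame it for the adjacency matrix of a random regular digraph of fixed degree, and so proved the oriented Kesten–McKay law. Their proof uses finite-field estimates. We share with it the idea of making a transposition and then reversing it, and the use of expansion and entropy counting.

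Han [Han], and Collins, Kitagawa, Miyagawa, Yuan and Zhong [CKMYZ], proved convergence to the Brown measure for polynomials in Ginibre and GUE matrices. Those arguments use the continuous distribution of the entries, which is not available for permutations.

*Spectra of free operators.* Lehner gave a variational formula for norms of free operators [Le1], and used Haagerup's inequality to find their spectra [Le2]. Miyagawa [Mi] showed that a rational function of free Haar unitaries is bounded once it is square-integrable. The first half of our criterion is in the same spirit.

For polynomials in free semicircular variables, [CKMYZ] proves that the Brown measure has the whole spectrum as its support. As in that paper, we show that a harmonic potential would force an irreducible block to be constant. For self-adjoint Jacobi operators on trees, a determinant formula related to our (4.1) is in [BBGSS].

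*Gaussian waves.* Backhausz and Szegedy [BS] showed, by an entropy inequality and the heat flow, that almost eigenvectors of random regular graphs are Gaussian. Dembo and McKenzie [DM] extended this to trees of finite cone type. Sections 5 and 6 adapt their method. Our entropy inequality is proved as in the heat-flow proof of the geometric Brascamp–Lieb inequality [CC]. The language of sheaves on graphs is Friedman's [Fr].

### 1.2. Main results

Loops and multiple edges are allowed; a loop gives two directed edges. Write $V$ for the vertices of $H$, $E$ for its directed edges, and $E_v$ for the edges leaving $v$. Fix $E^+\subset E$ containing one edge of each pair $\{e,e^{-1}\}$. Write $e\to f$ if $f$ leaves the head of $e$ and $f\ne e^{-1}$. The lift $H_n$ is defined by independent uniform permutations, one for each $e\in E^+$.

A *local operator* $M$ consists of integers $k_v\ge1$, complex $k_v\times k_v$ matrices $m_v$, and complex $k_u\times k_v$ matrices $m_e$ for $e=(u,v)\in E$. On a cover $G$ of $H$ it acts by
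$$(M_Gf)(u)=m_uf(u)+\sum_{x=(u,v)}m_xf(v).$$
Here and below, data attached to a vertex or edge of $G$ are those of its image in $H$, called its *type*. We write $\widetilde M$ for $M_T$ acting on $\ell^2$, and $M_n$ for $M_{H_n}$. The *new* eigenvalues of $M_n$ are those on functions that sum to zero on every fibre. Put $\kappa=\sum k_v$.

Let $S_u$ be the space of solutions $(a,(b_e)_{e\in E_u})$ of
$$m_ua+\sum_{e\in E_u}m_eb_e=0.\tag{1.1}$$
For $e=(u,v)$ let $C_e=\mathbb C^{k_u}\oplus\mathbb C^{k_v}$, identified with $C_{e^{-1}}$ by exchanging the summands. Define $R_e:S_u\to C_e$ by $R_e(a,b)=(a,b_e)$.

**Definition 1.2.** A *ratio system* is a family of subspaces $K_e\subset C_e$, $e\in E$, such that:

- (a) $C_e=K_e\oplus K_{e^{-1}}$ for all $e$;
- (b) the map $S_v\to\bigoplus_{f\in E_v}C_f/K_f$ is bijective for all $v$;
- (c) if $e$ enters $v$, and $s\in S_v$ has $R_fs\in K_f$ whenever $e\to f$, then $R_{e^{-1}}s\in K_e$.

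Each $c\in K_e$ is then $R_{e^{-1}}s$ for a unique $s$ as in (c). Define $t_{fe}:K_e\to K_f$ by $t_{fe}c=R_fs$. The *decay rate* $\alpha$ is the spectral radius of the map
$$\Phi(Y)_f=\sum_{e:\,e\to f}t_{fe}Y_et_{fe}^*.\tag{1.2}$$

When $k_v=1$ and $K_e$ is a line, its slope is the ratio $r_e\in\mathbb C\cup\{\infty\}$ of [AFH].

**Theorem 1.3.** *For any local operator $M$, the following are equivalent:*

1. *$\widetilde M$ has a bounded inverse;*
2. *$M$ has a ratio system with $\alpha<1$;*
3. *the linear equations*
$$R_eX_eR_e^*=\sum_{f:\,e\to f}R_{e^{-1}}X_fR_{e^{-1}}^*\qquad(e\in E)\tag{1.3}$$
*have no nonzero solution in which each $X_e$, $e\in E_v$, is a positive semidefinite operator on $S_v$.*

Let $\Delta$ be the Fuglede–Kadison determinant, normalized as in Section 2. Put $u(\lambda)=\log\Delta(\widetilde M-\lambda)$. The *Brown measure* of $\widetilde M$ is the probability measure $\mu=(2\pi\kappa)^{-1}\nabla^2u$.

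**Theorem 1.4.** *The support of $\mu$ equals the spectrum $\sigma(\widetilde M)$. Outside a semialgebraic set of dimension at most one, $\mu$ has a real-analytic density, given by (4.5). This density is positive almost everywhere on $\sigma(\widetilde M)$.*

**Theorem 1.5.** *The empirical eigenvalue distribution of $M_n$ converges weakly to $\mu$ in probability. The new spectrum of $M_n$ converges to $\sigma(\widetilde M)$ in Hausdorff distance, in probability. Moreover, for almost every $\lambda\in\mathbb C$,*
$$\tfrac1n\log|\det(M_n-\lambda)|\to u(\lambda)\quad\text{in probability},$$
*and $\|(M_n-\lambda)^{-1}\|\le n^{C}$ with probability tending to one, where $C$ depends only on $M$.*

The non-backtracking operator is local: take $k_v=\deg v$ and store the value on each directed edge at its tail. So Theorem 1.1 is a special case of Theorems 1.4 and 1.5.

Section 2 fixes notation and lists the results we quote. Section 3 proves Theorem 1.3, and Section 4 proves Theorem 1.4. Section 5 gives an entropy bound for random lifts. Section 6 deduces that Green functions on a lift are asymptotically Gaussian. Section 7 bounds the least singular value and proves Theorem 1.5. Sections 8 and 9 contain examples and open questions.

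## 2. Preliminaries

A *sheaf* $\mathcal F$ on $H$ consists of finite-dimensional complex spaces $S_v$ and $C_e=C_{e^{-1}}$, with linear maps $R_e:S_v\to C_e$ for $e\in E_v$. Subsheaves, quotients and morphisms have their usual meaning. Put
$$\chi(\mathcal F)=\sum_{v\in V}\dim S_v-\sum_{e\in E^+}\dim C_e .$$
A *section* on a cover $G$ assigns a vector $s(u)\in S_u$ to each vertex. For each edge $x=(u,v)$ above $E^+$, put
$$(\delta_Gs)(x)=R_xs(u)-R_{x^{-1}}s(v).$$
We call $\mathcal F$ *invertible* if $\delta_T$ is invertible on $\ell^2$. Definition 1.2 makes sense for any sheaf.

Section 1.2 attached a sheaf to $M$. To compare $M_G$ with $\delta_G$, consider the operator that sends an arbitrary family $(a(u),b_x)$ to the left sides of (1.1), together with the differences $b_x-a(v)$ for all $x=(u,v)$. Taking these differences as new variables makes the operator block triangular, with diagonal blocks $M_G$ and the identity.

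Suppose the left side of (1.1) is onto for every $u$. Then $\chi=0$. Splitting off the spaces $S_u$ gives a second triangular form, whose diagonal blocks are $\delta_G$ and an invertible operator acting on each vertex separately. If instead (1.1) is not onto for some $u$, then $\chi>0$ and $M_G$ is not onto. By (F1) below, in both cases $\widetilde M$ is invertible if and only if its sheaf is.

Operators on $T$ that commute with the deck group form a finite von Neumann algebra. Its trace $\tau$ sums the diagonal entries over a fundamental domain, and
$$\log\Delta(A)=\lim_{\eta\downarrow0}\tfrac12\tau\log(A^*A+\eta^2).$$
We quote the following facts.

**(F1)** [Lü]. If $\chi>0$, then $\delta_T$ has a kernel. If $\chi=0$ and $\delta_T$ is bounded below, then it is invertible. In particular, if $\mathcal F$ is invertible, so are its subsheaves with $\chi=0$ and the quotients by them.

**(F2)** [Br]. $\Delta$ is multiplicative, and on a block triangular operator it is the product of the determinants of the diagonal blocks. Along a holomorphic family, $\log\Delta$ is subharmonic, and it is harmonic where the family is invertible. There is a measure $\nu$ on $\sigma(A)$ with $\log\Delta(A-\lambda)=\int\log|z-\lambda|\,d\nu$ and $\int z^k\,d\nu=\tau(A^k)$.

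**(F3)** Haagerup's inequality [Ha]. A convolution operator on a free group, supported on words of length $k$, has norm at most $k+1$ times the $\ell^2$ norm of its coefficients. Given maps $t_{fe}$ for $e\to f$, define $\mathcal T$ on functions on the directed edges of $T$ by $(\mathcal Tc)_y=\sum_{x\to y}t_{yx}c_x$. Then $\tau(\mathcal T^k\mathcal T^{*k})=\operatorname{tr}\Phi^k(1)$, with $\Phi$ as in (1.2). Hence the spectral radius of $\mathcal T$ is the square root of that of $\Phi$.

**(F4)** [BC]. Restrict a fixed matrix polynomial in independent uniform permutations and their inverses to vectors of sum zero. Its norm converges in probability to the norm of the same polynomial in the regular representation of the free group. So if an operator on $T$ is invertible, its least singular value on the new part of $H_n$ is bounded below with probability tending to one.

We also use Chevalley's theorem, and selection and analytic cell decomposition for semialgebraic sets [BCR].

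With probability tending to one, $H_n$ has the following two properties.

**(L1)** For each fixed $r$, all but $o(n)$ vertices have a tree as their $r$-neighbourhood. Consequently $\frac1n\log\det(\delta^*\delta+\eta^2)\to\log\Delta(\delta_T^*\delta_T+\eta^2)$ for each fixed $\eta>0$.

**(L2)** Given $\epsilon>0$ there is $\epsilon_0>0$ such that every set of $k\le\epsilon_0n$ vertices spans at most $(1+\epsilon)k$ edges.

Both are first moment estimates. For (L2), the failure probability is at most $\sum_{k\le\epsilon_0n}(C(k/n)^\epsilon)^k=o(1)$.

We let $\Omega_n$ be a set of lifts, of probability tending to one, on which these properties hold with deterministic error terms. We will shrink $\Omega_n$ finitely many times. Asymptotic statements in Sections 5–7 refer to an arbitrary sequence of lifts in $\Omega_n$.

## 3. Ratio systems and balanced sheaves

**Definition 3.1.** A sheaf is *balanced* if its spaces carry inner products, and there are operators $p_e\ge0$ on $C_e$, such that
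$$R_eR_e^*=1,\qquad p_e+p_{e^{-1}}=1,\qquad \sum_{e\in E_v}R_e^*p_eR_e=1.\tag{3.1}$$

Taking traces shows that a balanced sheaf has $\chi=0$. For such a sheaf we write
$$N=\sum_v\dim S_v,\qquad \Pi_e=R_e^*R_e,\qquad t_{fe}=R_fR_{e^{-1}}^*\quad(e\to f).$$
Each $\Pi_e$ is an orthogonal projection. Multiplying the last identity in (3.1) by $R_f$ on the left and $R_f^*$ on the right gives
$$\Phi(1-p)=1-p.\tag{3.2}$$

The next theorem contains Theorem 1.3.

**Theorem 3.2.** *For a sheaf with $\chi\ge0$, the following are equivalent:*

1. *it is invertible;*
2. *it has a ratio system with $\alpha<1$;*
3. *(1.3) has no nonzero positive semidefinite solution;*
4. *it has no subsheaf with $\chi>0$ and no nonzero balanced subsheaf.*

*Proof.* (1)⇒(2). For $x=(u,v)$ in $T$, consider the $\ell^2$ sections $s$ on the half-tree beyond $x$ that have $\delta s=0$ there. Let $K_x$ be the space of their values $R_{x^{-1}}s(v)$. It depends only on the type of $x$. Since $\delta_T$ is injective, each value determines its section.

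A nonzero vector in $K_x\cap K_{x^{-1}}$, or in the kernel of the map in (b), would extend to an element of $\ker\delta_T$. Solving $\delta_Ts=c$ with $c$ supported on $x$ shows that $K_x+K_{x^{-1}}=C_x$. Solving it with $c$ supported on the edges at one vertex shows that the map in (b) is onto. Condition (c) is immediate.

The section with value $c\in K_x$ has values $\mathcal T^kc$ on the edges $k$ steps beyond $x$. It lies in $\ell^2$, so $\sum_k\operatorname{tr}\Phi^k(1)<\infty$ and $\alpha<1$.

(2)⇒(1). By (a)–(c), $S_v$ is the direct sum of the spaces $K_e$ over the edges $e$ entering $v$. Thus a section corresponds to a family $c_x\in K_x$, and for $x\in E_u$ we have $R_xs(u)=c_{x^{-1}}+(\mathcal Tc)_x$. Hence
$$\delta s(x)=((1-\mathcal T)c)_{x^{-1}}-((1-\mathcal T)c)_x .$$
By (a), $\delta_T$ is equivalent to $1-\mathcal T$, which is invertible by (F3).

(3)⇒(1). If (1) fails, then by (F1) there are unit sections $s_k$ with $\delta s_k\to0$. Orient $T$ toward a fixed end, so that each vertex has one parent edge. Let $X_e^{(k)}$ be the sum of $s_k(u)s_k(u)^*$ over the vertices $u$ whose parent edge has type $e$.

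If $e\to f$, each vertex with parent edge of type $f$ has exactly one child with parent edge of type $e$. So $X^{(k)}$ satisfies (1.3) up to $o(1)$. Its total trace is $1$, so any limit point is a nonzero solution.

(4)⇒(3). Given a nonzero solution, put $Q_v=\sum_{e\in E_v}X_e$ and $p_e=R_eX_eR_e^*$. By (1.3), $R_eQ_vR_e^*=p_e+p_{e^{-1}}=:Q_e$. The ranges of the $Q_v$ and $Q_e$ therefore form a nonzero subsheaf.

Give this subsheaf the inner products in which every $Q$ is the identity. Then $R_eR_e^*=1$, $p_e+p_{e^{-1}}=1$, and
$$\chi=\sum_{e\in E}\big(\operatorname{tr}X_e-\operatorname{tr}\Pi_eX_e\Pi_e\big)\ge0 .$$
If $\chi=0$, then $X_e=\Pi_eX_e\Pi_e=R_e^*p_eR_e$ for all $e$, and the subsheaf is balanced.

(1)⇒(4). A subsheaf with $\chi>0$ gives a kernel, by (F1). From a nonzero balanced subsheaf we construct approximate eigenfunctions.

Fix a directed edge $x$ of $T$ and $c_x\in C_x$. For the edges beyond $x$, define $c_y=t_{yy'}c_{y'}$, where $y'\to y$. Put $s=R_{y^{-1}}^*c_y$ at the head of each such $y$ that is fewer than $k$ steps from $x$, including $x$ itself, and put $s=0$ elsewhere. Then $\delta s$ is $\pm c_y$ at steps $0$ and $k$, and vanishes otherwise.

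Now sum over one $x$ of each type, and over the columns $c_x$ of $(1-p_x)^{1/2}$. By (3.2), the sum of $|c_y|^2$ at each step is $N$. So one of these sections is nonzero and satisfies $\|\delta s\|^2\le\frac2k\|s\|^2$. ∎

### 3.1. Simple sheaves

A nonzero sheaf is *simple* if $\chi=0$ and every nonzero proper subsheaf has $\chi<0$. By additivity of $\chi$, a nonzero morphism between simple sheaves is an isomorphism. In particular, the endomorphisms of a simple sheaf are scalars. By Theorem 3.2, a simple sheaf is either invertible or balanced.

**Lemma 3.3.** *Let a sheaf be simple and balanced. If subspaces $K_e\subset\ker p_e$ satisfy $t_{fe}K_e\subset K_f$ whenever $e\to f$, then either all $K_e=0$, or $C_e=K_e\oplus K_{e^{-1}}$ for all $e$. Consequently, either all $p_e$ are positive definite, or all $p_e$ are projections.*

We call these two cases *mixed* and *pure*.

*Proof.* Let $g\in E_v$ and $p_gc=c$. Applying (3.1) to $R_g^*c$ shows that $p_fR_fR_g^*c=0$ for all other $f\in E_v$. So the family $\ker p_e$ is itself invariant, and the spaces $R_g^*K_{g^{-1}}$, $g\in E_v$, are mutually orthogonal. Their sums, with the edge spaces $K_e\oplus K_{e^{-1}}$, form a subsheaf with $\chi=0$. This subsheaf is zero or everything. ∎

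Call a balanced sheaf *twisted* if it is simple and mixed, and at some vertex two of the projections $\Pi_e$ fail to commute. A *transport* is a product of the maps $R_{g^{-1}}^*R_g$ along a walk in $H$, with backtracking allowed.

**Lemma 3.4.** *In a twisted sheaf, each $S_v$ is spanned by the ranges of the operators $W[\Pi_e,\Pi_f]$, where $W$ is a transport ending at $v$.*

*Proof.* These spans form a nonzero subsheaf that is also preserved by the maps $R_e^*$. Its orthogonal complement is therefore a subsheaf. Both have $\chi\le0$, and the two values add up to zero. By simplicity the spans are everything. ∎

### 3.2. Duality

The *dual* $\mathcal G^\vee$ of a simple sheaf $\mathcal G$ has edge spaces $C_e^*$ and vertex spaces
$$S_v^\vee=\Big\{(c_e)_{e\in E_v}:\sum_e R_e^{\mathsf T}c_e=0\Big\}.$$
Its maps are $R_e^\vee c=\pm c_e$, with the plus sign for $e\in E^+$. By simplicity $(R_e)_{e\in E_v}$ is injective on $S_v$. So $\chi(\mathcal G^\vee)=0$ and $\mathcal G^{\vee\vee}\cong\mathcal G$. On a finite cover, $\ker\delta^\vee\cong\ker\delta^{\mathsf T}$.

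The dual is simple. Indeed, consider a subsheaf with edge spaces $A_e^\perp$, and put $B_v=\bigcap_{e\in E_v}R_e^{-1}A_e$. Counting dimensions shows that its $\chi$ is at most that of the subsheaf $(B,A)$ of $\mathcal G$. This is negative unless all $A_e=0$ or all $A_e=C_e$, and those two cases are immediate.

If $\mathcal G$ is mixed, so is $\mathcal G^\vee$. Identify $C_e^*$ with the complex conjugate of $C_e$. Use the squared norms $\sum_e\langle c_e,p_e^{-1}c_e\rangle$ on $S_v^\vee$ and $\langle c,(p_e(1-p_e))^{-1}c\rangle$ on $C_e^*$, and the weights $1-p_e$. To check (3.1), note that the vectors $(p_e^{-1/2}c_e)_e$ form the orthogonal complement of the range of the isometry $(p_e^{1/2}R_e)_e$. The projection onto this complement has diagonal blocks $1-p_e$.

## 4. The limiting measure

**Lemma 4.1.** *If a sheaf is balanced and all $p_e>0$, then $\Delta(\delta_T)=1$.*

*Proof.* By (3.2) and (F3), $\mathcal T$ has spectral radius at most $1$. Also $\tau(\mathcal T^k)=0$ for $k\ge1$. So the measure $\nu$ of (F2) for $\mathcal T$ satisfies $\int\log|1-tz|\,d\nu=0$ for $0<t<1$. For $|z|\le1$ we have $\sqrt t\,|1-z|\le|1-tz|\le2$. Letting $t\to1$, using the lower bound in one direction and Fatou's lemma in the other, gives $\Delta(1-\mathcal T)=1$.

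The rest is a form of the Ihara–Bass identity. Let $R$ send a section to the function $x\mapsto R_xs(u)$, $x\in E_u$, and let $J$ reverse edges. Then $\mathcal T=(RR^*-1)J$, so $(1-\mathcal T)J=1+J-RR^*$. Split $R$ into its $J$-even and $J$-odd parts $R_\pm$. The operator $1+J-RR^*$ is the Schur complement of the top left block in
$$\begin{pmatrix}1&R_+^*&R_-^*\\R_+&2&0\\R_-&0&0\end{pmatrix}.$$
Reversing the order of the columns makes this triangular. Since $R_-=\delta_T/\sqrt2$, we get $\Delta(1-\mathcal T)=2^N\Delta(R_-)^2=\Delta(\delta_T)^2$. ∎

In arbitrary bases, let $h_v,h_e$ be the Gram matrices of the balancing inner products. Lemma 4.1 then reads
$$2\log\Delta(\delta_T)=\sum_{v\in V}\log\det h_v-\sum_{e\in E^+}\log\det h_e.\tag{4.1}$$

### 4.1. Holomorphic families

Suppose that the matrices $R_e$ depend holomorphically on $\lambda$ in a disc, and that $h$ and $p$ are smooth in $\lambda$ and satisfy (3.1). On each space use the Chern connection
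$$\nabla'=\partial_\lambda+h^{-1}\partial_\lambda h,\qquad \nabla''=\partial_{\bar\lambda},$$
and the induced connection on linear maps. Thus $(\nabla'A)^*=\nabla''(A^*)$. The curvature $\Theta=[\nabla',\nabla'']$ is self-adjoint, with trace $-\partial\bar\partial\log\det h$.

Put $\beta_e=\nabla'R_e$. Since $\nabla''R_e=0$, we have $\nabla''\beta_e=R_e\Theta_v-\Theta_eR_e$ for $e\in E_v$. Applying $\nabla'$ and then $\nabla''$ to $R_eR_e^*=1$ gives
$$\beta_eR_e^*=0,\qquad\Theta_e=R_e\Theta_vR_e^*+\beta_e\beta_e^*.\tag{4.2}$$
Multiply the second identity by $p_e$, take traces, and sum over $E$. In the mixed case, (3.1) and (4.1) give
$$2\,\partial\bar\partial\log\Delta(\delta_T)=\sum_{e\in E}\operatorname{tr}(p_e\beta_e\beta_e^*).\tag{4.3}$$

**Lemma 4.2.** *Suppose the sheaves $\mathcal G(\lambda)$ of such a family are simple, and that one of the following holds throughout the disc:*

1. *all $\beta_e=0$;*
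2. *the sheaves are mixed, and at each vertex the $\Pi_e$ commute;*
3. *the sheaves are pure.*

*Then the $\mathcal G(\lambda)$ are all isomorphic on some smaller disc.*

*Proof.* (1) Parallel transport commutes with the $R_e$, so it gives the isomorphisms.

(2) For $A\subset E_v$, let $S_{v,A}$ be the joint eigenspace on which $\Pi_e=1$ exactly for $e\in A$. If it is nonzero then $|A|\ge2$, by (3.1) and $p_e<1$. On the other hand,
$$\sum_{v,A}|A|\dim S_{v,A}=\sum_{e\in E}\dim C_e=2N .$$
So only sets with $|A|=2$ occur, and for these $S_{v,A}=\bigcap_{g\notin A}\ker R_g$. On a smaller disc these spaces are holomorphic subbundles. Hence so is $\operatorname{ran}R_e^*=\sum_{A\ni e}S_{v,A}$. It follows that $\beta_e^*=\nabla''R_e^*$ takes values in $\operatorname{ran}R_e^*$. By (4.2) it also takes values in $\ker R_e$. So $\beta_e=0$, and (1) applies.

(3) Put $\psi_e=\nabla''p_e$. Then $\psi_{e^{-1}}=-\psi_e$ and $\psi_e=\psi_ep_e+p_e\psi_e$. Applying $\nabla''$ to the last identity in (3.1) gives
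$$\sum_{e\in E_v}(\beta_e^*+R_e^*\psi_e)p_eR_e=-\sum_{e\in E_v}R_e^*p_e\psi_eR_e .$$
The isometry $(p_eR_e)_e:S_v\to\bigoplus_e\operatorname{ran}p_e$ is unitary, since the dimensions agree. Take squared Hilbert–Schmidt norms, use $R_e\beta_e^*=0$, and sum over $v$:
$$\sum_{e\in E}\|\beta_e^*p_e\|^2+\sum_{e\in E}\|\psi_ep_e\|^2=\sum_{e\in E}\|p_e\psi_e\|^2.$$
The last two sums are equal, because $p_e\psi_e=-\psi_{e^{-1}}p_{e^{-1}}$. Therefore
$$p_e\beta_e=0,\qquad\sum_{e\in E_v}R_e^*\psi_eR_e=0 .$$

*Suppose $\psi\ne0$ on some disc.* Consider the linear system
$$\sum_{e\in E_v}\overline{R_e(\lambda')}^{\,\mathsf T}\phi_eR_e(\lambda)=0\quad(v\in V),\qquad\phi_{e^{-1}}=-\phi_e .$$
For $\lambda'=\lambda$ it has the nonzero solution $\phi_e=h_e\psi_e$. Its minors are holomorphic in $(\lambda,\overline{\lambda'})$, so it has a nonzero solution for all $\lambda,\lambda'$. Such a solution is a nonzero morphism from $\mathcal G(\lambda)$ to the complex conjugate of $\mathcal G(\lambda')^\vee$. Both sheaves are simple, so they are isomorphic. Fixing $\lambda'$ gives the claim.

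*Suppose $\psi\equiv0$.* Then $p_e$ is parallel, so it commutes with $\Theta_e$. Applying $\nabla''$ to $p_e\beta_e=0$ gives $p_eR_e\Theta_v=p_e\Theta_eR_e$. Hence $\Theta_v=\sum_{e\in E_v}R_e^*p_e\Theta_eR_e$. Put $z_e=(1-p_e)\Theta_e$. Then (4.2) becomes
$$z=\Phi(z)+\beta\beta^* .$$
Since $-C(1-p)\le z\le C(1-p)$, (3.2) shows that $\Phi^k(z)$ is bounded. So the series $Y=\sum_k\Phi^k(\beta\beta^*)$ converges.

The ranges of the $Y_e$ form an invariant family of subspaces of the $\ker p_e$. By Lemma 3.3, either $Y=0$ or $Y\ge c(1-p)$ for some $c>0$. The second option contradicts (3.2), since $\Phi^k(Y)\to0$. So $\beta=0$, and (1) applies. ∎

### 4.2. The sheaf of $M-\lambda$

**Proposition 4.3.** *There is a closed semialgebraic set $\mathcal Z\subset\mathbb C$, of dimension at most one, with the following properties on each component of its complement.*

1. *There are holomorphic families of simple sheaves $\mathcal G_1,\dots,\mathcal G_\ell$, with operators $\delta_1,\dots,\delta_\ell$, and a nonvanishing holomorphic function $c$, such that*
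$$\Delta(\widetilde M-\lambda)=|c|\prod_j\Delta(\delta_{j,T}),\qquad|\det(M_n-\lambda)|=|c|^n\prod_j|\det\delta_{j,H_n}| .\tag{4.4}$$
*The $\mathcal G_j$ are the successive quotients of a filtration of the sheaf of $M-\lambda$.*
2. *Each $\mathcal G_j$ is either invertible throughout, or has a real-analytic balanced structure in which $\mathcal G_j$ and $\mathcal G_j^\vee$ are twisted, and $\beta$ does not vanish identically on any disc.*

*Proof.* Exclude the eigenvalues of the $m_v$ and of $M_H$. The sheaf $\mathcal F(\lambda)$ of $M-\lambda$ then has $\chi=0$, and depends rationally on $\lambda$ in the coordinates $b$ of (1.1). It has no subsheaf with $\chi>0$, since $\delta_H$ is injective.

Let $\ell$ be the greatest length of a strict chain of subsheaves with $\chi=0$ that occurs for infinitely many $\lambda$. The pairs consisting of $\lambda$ and such a chain form an algebraic variety. Its projection to $\mathbb C$ is infinite, so it contains a curve whose projection is cofinite. For all but finitely many $\lambda$, the chains on this curve cannot be refined, so their quotients are simple. After removing a set of dimension at most one, choose a branch of the curve and algebraic bases adapted to the chain. The triangular forms of Section 2 now give (4.4).

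Next we claim that a fixed non-invertible sheaf is isomorphic to $\mathcal G_j(\lambda)$ for only finitely many $\lambda$. Consider the set of $\lambda$ for which it is a quotient of two nested subsheaves of $\mathcal F(\lambda)$ with $\chi=0$. This set is constructible, so it is finite or cofinite. By (F1) it lies in the bounded set $\sigma(\widetilde M)$, so it is finite.

By Theorem 3.2, $\mathcal G_j(\lambda)$ is non-invertible exactly when (3.1) can be solved, and this is a semialgebraic condition. Enlarge $\mathcal Z$ so that, on each component, $\mathcal G_j$ is either invertible throughout or has an analytic semialgebraic balanced structure. We may also assume that purity, and commutativity of the $\Pi_e$, each hold everywhere or nowhere on the component.

Lemma 4.2 and the claim show that the structure is twisted and that $\beta$ vanishes identically on no disc. After enlarging $\mathcal Z$ once more, the same argument applies to the mixed family $\mathcal G_j^\vee$. ∎

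*Proof of Theorem 1.4.* By (4.3) and (4.4), the density of $\mu$ outside $\mathcal Z$ is
$$\frac1{\pi\kappa}\sum_{j}\sum_{e\in E}\operatorname{tr}\big(p_{j,e}\,\beta_{j,e}\,\beta_{j,e}^*\big),\tag{4.5}$$
where $j$ runs over the non-invertible factors. There is at least one such factor at each point of $\sigma(\widetilde M)\setminus\mathcal Z$. By Proposition 4.3 and analyticity, the density is positive almost everywhere on $\sigma(\widetilde M)$.

The support of $\mu$ lies in the spectrum, by (F2). Suppose that $\mu$ vanishes on a disc centred at $\lambda_0\in\sigma(\widetilde M)$. Then $u$ is harmonic on this disc, and the part of the spectrum inside it lies in $\mathcal Z$. Choose a circle in the disc, centred at $\lambda_0$, that meets the spectrum in a finite set.

Put $X(\lambda)=\widetilde M-\lambda$. The number $\|X(\lambda)^{-1}\|^{-1}$ is the least $s\ge0$ for which the local operator $\left(\begin{smallmatrix}-s&X\\X^*&-s\end{smallmatrix}\right)$ is not invertible. By Theorem 1.3 it is a semialgebraic function of $\lambda$. So $\log\|X(\lambda)^{-1}\|$ has a finite average $A$ over the circle.

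Write $X(\lambda_0)=U|X(\lambda_0)|$ with $U$ unitary. Let $Q\ne0$ be the spectral projection of $|X(\lambda_0)|$ on $[0,\epsilon]$. The function
$$w(\lambda)=\log\Delta\big(X(\lambda)(1-Q)+UQ\big)-u(\lambda)$$
is subharmonic on the disc, and $w(\lambda_0)\ge\tau(Q)\log(1/\epsilon)$. Outside the spectrum, triangularity gives
$$w(\lambda)=\log\Delta\big(1-Q+X(\lambda)^{-1}UQ\big)\le\tau(Q)\log\|X(\lambda)^{-1}\| .$$
Averaging over the circle gives $\log(1/\epsilon)\le A$ for every $\epsilon>0$, a contradiction. ∎

## 5. An entropy bound for random lifts

In this section the sheaf is nonzero and balanced, but not necessarily simple. We view its spaces as real Euclidean spaces. We write $h$ for differential entropy, $I$ for mutual information, and $J$ for the Fisher information matrix.

Let $\nu=(\nu_v)$ be probability laws on the spaces $S_v$. Let $s_v^t$ be a sample of $\nu_v$ plus an independent Gaussian of covariance $t$ times the identity. Let $w_v$ be the logarithm of the density of $s_v^t$, and for $e\in E_v$ let $w_e$ be that of $R_es_v^t$. Define
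$$\mathcal D(\nu,t)=\sum_v\sum_{e\in E_v}\mathbb E\,\Big|p_e^{1/2}\big(R_e\nabla w_v(s^t_v)-\nabla w_e(R_es^t_v)\big)\Big|^2 .$$
If the laws converge weakly, the smoothed densities and their gradients converge pointwise. By Fatou's lemma, $\int_0^\infty\mathcal D(\nu,t)\,dt$ is lower semicontinuous in $\nu$.

**Lemma 5.1.** *For each $e=(u,v)\in E^+$, let $(s_u,s_v)$ be a coupling of $\nu_u$ and $\nu_v$ with a bounded, compactly supported density. Put $c_e=R_es_u$, $c_{e^{-1}}=R_{e^{-1}}s_v$ and $d_e=c_e-c_{e^{-1}}$. Then*
$$\Sigma:=\sum_{v}h(\nu_v)-\sum_{e\in E^+}I(c_e;c_{e^{-1}})\le\sum_{e\in E^+}h(d_e)-\frac12\int_0^\infty\mathcal D(\nu,t)\,dt .$$

*Proof.* Add one and the same Gaussian of covariance $t$ to $c_e$ and $c_{e^{-1}}$, obtaining $c_e^t$ and $c_{e^{-1}}^t$. Their difference is still $d_e$. Since $R_eR_e^*=1$, the variable $c^t_e$ has the law of $R_es_u^t$. Put
$$\Sigma(t)=\sum_vh(s_v^t)+\sum_{e\in E^+}\Big[h(d_e)+h(c_e^t\mid d_e)-h(c_e^t)-h(c_{e^{-1}}^t)\Big].$$
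As $t\to0$ this tends to $\Sigma$. As $t\to\infty$ it tends to $\sum h(d_e)$, because the Gaussian terms cancel when $\chi=0$.

By convexity of Fisher information, the matrix $J(c_e^t\mid d_e)=J(c_{e^{-1}}^t\mid d_e)$ dominates both $J(c_e^t)$ and $J(c_{e^{-1}}^t)$. Since $(1-p_e)+(1-p_{e^{-1}})=1$,
$$\operatorname{tr}J(c_e^t\mid d_e)\ge\operatorname{tr}(1-p_e)J(c_e^t)+\operatorname{tr}(1-p_{e^{-1}})J(c_{e^{-1}}^t).$$
De Bruijn's identity and (3.1) now give
$$2\Sigma'(t)\ge\sum_v\sum_{e\in E_v}\operatorname{tr}\,p_e\big(R_eJ(s_v^t)R_e^*-J(c_e^t)\big)=\mathcal D(\nu,t).$$
The last equality holds because $\nabla w_e$ is the conditional expectation of $R_e\nabla w_v$ given $R_es_v^t$. Integrate over $t$. ∎

Put $\gamma=1/(16N)$ and $\eta=n^{-\gamma/4}$. Write $\|s\|_1=\sum_u|s(u)|$.

**Proposition 5.2.** *The sets $\Omega_n$ can be chosen so that the following holds. Let $f=f_n$ be sections with $\|f\|_1=O(n)$ and with $\delta f$ supported on $O(1)$ edges. Suppose that the empirical law of $f$ on the fibre over each $v$ converges to $\nu_v$. Then*
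$$\frac12\int_0^\infty\mathcal D(\nu,t)\,dt\le\liminf_{n\to\infty}\frac1n\log\det(\delta^*\delta+\eta^2).$$

*Proof.* Partition each $S_v$ into cubes of side $n^{-\gamma}$. The *profile* of a section records, for each $e\in E^+$, the empirical law of the pair of cubes at the two ends of an edge of type $e$. We consider only profiles of sections with $\|s\|_2^2\le n^{1+\gamma}$.

For such a section, at most $n^{1-\gamma}$ vertices have $|s|>n^\gamma$, and the other values lie in $O(n^{1/4})$ cubes. So a profile has $O(n^{1-\gamma})$ atoms, chosen from polynomially many. There are therefore $e^{o(n)}$ profiles, and Stirling's formula applies to all of them with a uniform error $e^{o(n)}$.

Given a profile, choose a pair of cubes according to it, and then independent uniform points in the two cubes. This produces couplings as in Lemma 5.1, and hence a number $\Sigma$.

The sections with the prescribed cube frequencies on the fibres have volume at most $\exp(n\sum_v h(\nu_v))$. For each of them, a uniform permutation produces the prescribed pair frequencies with probability $\exp(-nI'+o(n))$. Here $I'$ is the mutual information of the two cubes, which is at least $I(c_e;c_{e^{-1}})$. By Markov's inequality we may assume that on $\Omega_n$, for every profile,
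$$\operatorname{vol}\{\text{sections with this profile}\}\le e^{n\Sigma+o(n)}.\tag{5.1}$$

Put $\theta=n^{-\gamma}$ and $K=n^{\gamma/2}$. Let $f'$ be $f$ with all values of norm greater than $K$ replaced by zero. Then $\delta f'$ is bounded by $2K$, and it vanishes outside $O(n/K)$ *exceptional* edges. Consider the ellipsoid
$$\{f'+g:\ \|\delta g\|_2^2+\eta^2\|g\|_2^2\le Nn\theta\}.$$
Its volume is $(\pi e\theta)^{Nn}e^{o(n)}/\det(\delta^*\delta+\eta^2)$. Its members have $\|g\|_2^2=o(n)$, and they satisfy the norm restriction above. Some profile accounts for a fraction $e^{-o(n)}$ of this volume. The vertex laws of that profile converge to $\nu$.

It remains to bound $h(d_e)$ for this profile. Take a member $f'+g$ having the profile. At a uniformly random edge of type $e$, we have $d_e=\delta f'+\delta g+O(n^{-\gamma})$. Bound $h(d_e)$ by its cross-entropy with a mixture of two complex Gaussians, of variances $\theta$ and $K^2$ per coordinate, the second having weight $1/n$.

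The exceptional edges contribute $O(K^{-1}\log n)+o(1)=o(1)$. On the other edges, the sum over $e$ of the expectations of $|d_e|^2$ is at most $N\theta(1+o(1))$. Thus
$$\sum_{e\in E^+}h(d_e)\le N\log(\pi e\theta)+o(1).$$
Combine this with (5.1), Lemma 5.1 and lower semicontinuity. ∎

**Corollary 5.3.** *If all $p_e>0$, then $\frac1n\log\det(\delta^*\delta+\eta^2)\to0$. Every limit $\nu$ as in Proposition 5.2 has $\mathcal D(\nu,t)=0$ for almost all $t$.*

*Proof.* By (L1), Lemma 4.1 and monotonicity in $\eta$, the upper limit is at most $0$. Taking $f=0$ in Proposition 5.2 shows that the lower limit is at least $0$. The second statement follows from the same proposition. ∎

## 6. Green functions on a random lift

We first show that a section with few sources cannot concentrate on a small set.

**Lemma 6.1.** *For a twisted sheaf there are $\epsilon_0,\epsilon_1,c>0$ such that the following holds on $\Omega_n$. If $s\neq0$ and $\|\delta s\|_1\le\epsilon_1\|s\|_1$, then $|s(u)|>c\|s\|_1/n$ at more than $\epsilon_0n$ vertices.*

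*Proof.* We claim that $\|s\|_1\le C\|\delta s\|_1$ for every $s$ supported on at most $\epsilon_0n$ vertices.

Put $\varphi_x(y)=\langle y,p_xy\rangle/|y|$, with $\varphi_x(0)=0$. This function is Lipschitz, and $\varphi_x(y)+\varphi_{x^{-1}}(y)=|y|$. Define
$$a(u)=\sum_{x\in E_u}\varphi_x(R_xs(u))-|s(u)| .$$
For $s(u)\ne0$, (3.1) gives
$$a(u)=\sum_{x\in E_u}\varphi_x(R_xs(u))\Big(1-\frac{|R_xs(u)|}{|s(u)|}\Big).$$
All terms are nonnegative. Since $p_x>0$, the numbers $b_x=\min\big(|\Pi_xs(u)|,\,|(1-\Pi_x)s(u)|\big)$ satisfy
$$b_x^2\le C|s(u)|\,a(u).\tag{6.1}$$
Group the terms of $\sum_u a(u)$ by edges, and apply (L2) to the level sets of $|s|$:
$$\sum_ua(u)\le\sum_{\text{edges }uv}\min(|s(u)|,|s(v)|)-\|s\|_1+C\|\delta s\|_1\le\epsilon\|s\|_1+C\|\delta s\|_1.\tag{6.2}$$

Transporting $s(u)$ across an edge $x=(u,v)$ gives either $s(v)$ or $0$, up to an error $b_{x^{-1}}+|\delta s(x)|$. Also, $|[\Pi_x,\Pi_y]s(v)|\le C(b_x+b_y)$ for $x,y\in E_v$. By Lemma 3.4, $|s(u)|$ is at most a constant times a finite sum of terms $|[\Pi_x,\Pi_y]Ws(u)|$, with $W$ a transport. Summing over $u$ gives
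$$\|s\|_1\le C\sum_xb_x+C\|\delta s\|_1 .$$
By (6.1), (6.2) and Cauchy–Schwarz,
$$\|s\|_1\le C\sqrt{\|s\|_1\big(\epsilon\|s\|_1+\|\delta s\|_1\big)}+C\|\delta s\|_1 .$$
The constant does not depend on $\epsilon$, so a small $\epsilon$ proves the claim.

Now let $s$ be arbitrary, and suppose $|s|>t$ at no more than $\epsilon_0n$ vertices. Applying the claim to $s1_{\{|s|>t\}}$ gives $\|s\|_1\le C\|\delta s\|_1+Cnt$. The lemma follows, with $\epsilon_1=1/(2C)$. ∎

**Lemma 6.2.** *For a simple mixed sheaf, suppose that $\delta s$ is supported on edges whose $r$-neighbourhoods are disjoint trees. Then $\|\delta s\|_1\le(C/r)\|s\|_1$.*

*Proof.* Let $i$ be one of these edges, and choose a unit functional $y'$ with $\langle y',\delta s(i)\rangle=|\delta s(i)|$. Using the maps $(R^\vee_x)^*$, extend $y'$ to a bounded section $c$ of the dual sheaf on the neighbourhood of $i$, with $\delta^\vee c=0$.

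At every vertex, $\sum_{x\in E_u}\langle c_x,R_xs(u)\rangle=0$. Sum this over the vertices within distance $k<r$ of $i$. All interior edges except $i$ cancel. So $|\delta s(i)|$ is at most $C$ times the sum of $|s|$ over the vertices at distance $k$. Sum over $k$ and $i$. ∎

Call a sequence of tuples $(f_1,\dots,f_a)$ of sections, with $a$ fixed, *normalized* if:

- each $\delta f_l$ is supported on $O(1)$ edges;
- $\|\delta f\|_1\le\epsilon_1\|f\|_1$ for all $f$ in their span;
- $\|f_l\|_1=n$, and $\|\sum z_lf_l\|_1\ge n\max|z_l|$ for all $z\in\mathbb C^a$.

By Auerbach's lemma, every $a$-dimensional space of sections has a basis with the third property.

**Proposition 6.3.** *Let $\mathcal G_1,\mathcal G_2$ be non-isomorphic twisted sheaves for which $\delta_H$ is injective. Take a normalized tuple for each, and regard the two tuples as one section $f$ of $\mathcal G=\mathcal G_1^a\oplus\mathcal G_2^a$. Then the empirical laws of $f$ are tight. Every limit law of $R_ef$ gives measure zero to the zero set of every nonzero complex polynomial on the edge space of $\mathcal G$. The same holds with $\mathcal G_2$ omitted.*

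*Proof.* Tightness follows from $\|f\|_1=O(n)$. Let $\nu$ be a limit. For $e=(u,v)$, the laws $R_e\nu_u$ and $R_{e^{-1}}\nu_v$ agree, so $w_e=w_{e^{-1}}$. By Corollary 5.3, for some $t>0$ we have $R_e\nabla w_v(s)=\nabla w_e(R_es)$ for all $s$ and all $e\in E_v$. Thus
$$w_v(s)=w_e(R_es)+\text{a function of }(1-\Pi_e)s.\tag{6.3}$$

*The laws are Gaussian.* Let $A_v$ be the real subspace of directions in which the Hessian of $w_v$ has identically zero derivative. Define $A_e$ in the same way. By (6.3), $R_eA_v\subset A_e$ and $R_e^*A_e\subset A_v$. So these subspaces are preserved by transports.

Let $\vartheta$ be the third derivative of $w_v$ at any point. By (6.3), $\Pi_e$ can be moved from any argument of $\vartheta$ to any other. Hence
$$\vartheta(\Pi_e\Pi_fx,y,z)=\vartheta(x,\Pi_ey,\Pi_fz)=\vartheta(\Pi_f\Pi_ex,y,z).$$
So $A_v$ contains the range of $[\Pi_e,\Pi_f]$. By Lemma 3.4, applied to each summand, $A_v=S_v$. Thus $w_v$ is quadratic, and $\nu_v$ is a possibly degenerate Gaussian. The means form an element of $\ker\delta_H$, so they vanish.

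*The supports span.* Let $B_v$ be the complex span of the support of $\nu_v$. By (6.3), the covariance of $\nu_v$ commutes with each $\Pi_e$. So the $B_v$ form a subsheaf preserved by the maps $R_e^*$, and the orthogonal projection onto its complement is an endomorphism of $\mathcal G$.

If this projection were nonzero, there would be a nonzero morphism from $\mathcal G$ to $\mathcal G_1$ or $\mathcal G_2$ that kills $B$. By simplicity, such a morphism is a nontrivial linear combination of the coordinates of one tuple. That combination of sections would tend to zero in distribution, contradicting Lemma 6.1.

So $R_e\nu_v$ is a Gaussian whose support is a real subspace that spans the edge space over $\mathbb C$. A nonzero complex polynomial cannot vanish identically on such a subspace. ∎

## 7. The least singular value

**Proposition 7.1.** *Let $\mathcal G$ and $\mathcal G^\vee$ be twisted, and suppose that $\delta$ is invertible on every finite lift of $H$. Then $\|\delta_{H_n}^{-1}\|=O(n^7)$ with probability tending to one.*

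*Proof.* For an edge $x=(u,v)$ of the lift above $E^+$, let $\rho_xs=R_{x^{-1}}s(v)$. Let $\iota_x$ place a vector on the edge $x$. Put
$$g_{xy}=\rho_x\delta^{-1}\iota_y,$$
and define $g^\vee_{xy}$ in the same way for the dual. Summing $\sum_{x\in E_u}\langle c_x,R_xs(u)\rangle=0$ over all vertices gives
$$\sum_x\big[\langle\delta^\vee c(x),\rho_xs\rangle+\langle\rho_x^\vee c,\delta s(x)\rangle+\langle\delta^\vee c(x),\delta s(x)\rangle\big]=0 .$$
Taking point sources for $s$ and $c$, we obtain
$$g_{xy}+(g_{yx}^\vee)^{\mathsf T}=-1_{\{x=y\}}.\tag{7.1}$$

Fix $e\in E^+$ with $C_e\ne0$. The letters $i,i',j$ will denote edges of type $e$, labelled by their tails. Exchanging the heads of $i\ne j$ adds $(\iota_i-\iota_j)(\rho_i-\rho_j)$ to $\delta$. Put
$$\Gamma_{ij}=1+g_{ii}+g_{jj}-g_{ij}-g_{ji}.$$
The new lift is also invertible, so $\Gamma_{ij}$ is invertible. The exchange replaces $\rho_i-\rho_j$ by its negative. The Woodbury formula therefore shows that
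$$\text{in the new lift, }\Gamma_{ij}\text{ is replaced by }\Gamma_{ij}^{-1}.\tag{7.2}$$

We write $\Gamma_{ij}$ in a form suited to Proposition 6.3. Put $A_i=g_{ii}+\frac12$. There are two cases.

*The case $\mathcal G\not\cong\mathcal G^\vee$.* Put $\mathcal L=\operatorname{End}C_e$, $\hat g_{ji}=(g_{ji},g^\vee_{ji})$ and $L(Y,Y')=Y-Y'^{\mathsf T}$.

*The case $\mathcal G\cong\mathcal G^\vee$.* A morphism $\mathcal G\to\mathcal G^\vee$ is a family of bilinear forms on the edge spaces, and its transpose is again a morphism. So we can choose an isomorphism whose form $\omega$ on $C_e$ is symmetric or skew. Put $Y^\dagger=\omega^{-1}Y^{\mathsf T}\omega$ and
$$\mathcal L=\{Y:Y^\dagger=-Y\},\qquad\hat g_{ji}=g_{ji},\qquad L(Y)=Y-Y^\dagger .$$
Here $g_{ji}^\vee=\omega g_{ji}\omega^{-1}$, and $\omega\mathcal L$ is the space of all skew or all symmetric matrices.

In both cases $L$ maps onto $\mathcal L$, and (7.1) gives $A_i\in\mathcal L$ and
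$$\Gamma_{ij}=A_j+A_i-L(\hat g_{ji})\in\mathcal L.\tag{7.3}$$
In particular, the determinant is not identically zero on $\mathcal L$.

Every invertible $Y\in\mathcal L$ is within $C\|Y^{-1}\|^{-1}$ of a singular element of $\mathcal L$. This is clear in the first case. In the second, replace $\omega Y$ by $P^{\mathsf T}\omega YP$, where $P$ is the orthogonal projection that kills a least singular vector of $\omega Y$.

Let $I$ be a tuple of $m$ edges of type $e$, with $m$ fixed. Call $I$ *separated* if Lemma 6.2 applies to it with $r$ so large that $C/r\le\epsilon_1$, for both $\mathcal G$ and $\mathcal G^\vee$. All but a fraction $o(1)$ of tuples are separated.

For a separated $I$, choose a normalized basis $f_1,\dots,f_a$ of the sections $s$ with $\delta s$ supported on $I$. Let $Z_j$ be the matrix with columns $\rho_jf_l$. Let $\Lambda_iy\in\mathbb C^a$ be the coordinates of $\delta^{-1}\iota_iy$ in this basis. Then $g_{ji}=Z_j\Lambda_i$. Since $\delta$ is bounded on $\ell^1$, the square matrix $\Lambda=(\Lambda_i)_{i\in I}$ has $\|\Lambda^{-1}\|=O(n)$.

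In the first case, do the same for the dual, and let $Z_j$ and $\Lambda_i$ denote pairs. In both cases, then, $\hat g_{ji}=Z_j\Lambda_i$. Proposition 6.3 applies to the law of $Z_j$ for uniformly random $j$.

**Step 1: $\|\Gamma_{ij}^{-1}\|\le n^2$ for all but $o(n^2)$ pairs.**

Let $d=\dim\mathcal L$ and $m=d+1$. Consider the tuples $(Y_1,\dots,Y_m)\in\mathcal L^m$ for which some $A\in\mathcal L$ makes every $A+Y_k$ singular. They form a set of dimension at most $d+m(d-1)<md$. So they are zeros of a fixed nonzero polynomial $\Psi$.

Suppose that, along a subsequence, the bound fails for a fraction $c>0$ of pairs. By Hölder's inequality there is a separated $m$-tuple $I$ such that, for a fraction at least $c^m/2$ of the edges $j$, it fails for every $i\in I$. Define
$$P_n(Z)=\Psi\Big(\big(A_i-L(Z\Lambda_i)\big)_{i\in I}\Big).$$
The map $Z\mapsto(L(Z\Lambda_i))_{i\in I}$ is onto $\mathcal L^m$, with a right inverse of norm $O(n)$. In particular $P_n$ is a nonzero polynomial of bounded degree.

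For each of these $j$, perturbations of size $O(n^{-2})$ within $\mathcal L$ make all the $\Gamma_{ij}$, $i\in I$, singular. By (7.3), $Z_j$ is then within $O(1/n)$ of a zero of $P_n$. Scale the coefficients of $P_n$ to have norm one, and pass to a subsequence. We obtain a nonzero polynomial whose zero set has positive measure for a limit law of $Z_j$. This contradicts Proposition 6.3.

**Step 2: $\|\delta^{-1}(\iota_i-\iota_{i'})\|=O(n^4)$ for all but $o(n^2)$ pairs.**

For fixed $i,j$, the exchange preserves the law of $H_n$. By (7.2) and Step 1, the expected fraction of pairs with $\|\Gamma_{ij}\|>n^2$ tends to zero. Shrink $\Omega_n$ so that this fraction is $o(1)$ on $\Omega_n$.

Then all but $o(n^2)$ pairs $I=(i,i')$ are separated and have the following property. For at least half of the edges $j$, the matrix
$$\Gamma_{ij}-\Gamma_{i'j}=A_i-A_{i'}-L\big(Z_j(\Lambda_i-\Lambda_{i'})\big)$$
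has norm at most $2n^2$.

The right side is an affine function of $Z_j$, and its linear part has norm at least $c\|\Lambda_i-\Lambda_{i'}\|$. This is clear in the first case. In the second, take $Z$ of rank one. By compactness it suffices to show that for each nonzero functional $\phi$ there is $y$ with $L(y\otimes\phi)\ne0$. If $\dim C_e\ge2$, choose $y$ outside the line through $\omega^{-1}\phi$, which contains the range of $(y\otimes\phi)^\dagger$. If $\dim C_e=1$, use $\mathcal L\neq0$.

Suppose that $\|\Lambda_i-\Lambda_{i'}\|>n^3$ along a sequence of such pairs. Normalize the affine function and pass to a limit. We obtain a nonzero affine function that vanishes with probability at least $1/2$, contradicting Proposition 6.3. So $\|\Lambda_i-\Lambda_{i'}\|\le n^3$ for large $n$. Since $\|f_l\|_1=n$, this proves Step 2.

**Step 3: conclusion.**

Take any edge $x$ above $E^+$ and a unit vector $y'\in C_x^*$. Put $c=(\delta^\vee)^{-1}\iota_xy'$. By (7.1), $\rho_i^\vee c=-g_{xi}^{\mathsf T}y'$ for $i\neq x$. By Step 2,
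$$|\rho^\vee_ic-\rho^\vee_{i'}c|=O(n^4)$$
for all but $o(n^2)$ pairs.

If $\|c\|_1\ge n^6$ along a subsequence, then $nc/\|c\|_1$ is a normalized tuple of length one. Its limit law on edges of type $e$ is a point mass, contradicting Proposition 6.3. So $\|c\|_1<n^6$ for large $n$, uniformly in $x$ and $y'$.

By (7.1), every $g_{xy}$ is $O(n^6)$. By (3.1), a vector in $S_u$ is controlled by its images under the $R_x$. Hence every entry of $\delta^{-1}$ is $O(n^6)$, and $\|\delta^{-1}\|=O(n^7)$. ∎

*Proof of Theorem 1.5.* Fix $\lambda\notin\mathcal Z$ that is not an eigenvalue of $M$ on any finite lift. This excludes a null set. By (4.4), each factor $\mathcal G_j$ has invertible $\delta$ on every finite lift. We show that for each factor, with probability tending to one,
$$\|\delta^{-1}\|=O(n^7),\qquad\tfrac1n\log|\det\delta|=\log\Delta(\delta_T)+o(1).\tag{7.4}$$

Suppose first that the factor is invertible. Its singular values are bounded below by (F4) on the new part, and by invertibility of $\delta_H$ on the old part. Then (L1) gives (7.4).

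Otherwise Propositions 4.3 and 7.1 apply. Use the balancing inner products, so that $\Delta(\delta_T)=1$; a change of inner products alters both sides of the second formula in (7.4) equally. Fix $\eta_0>0$. For large $n$, every singular value $s\ge cn^{-7}$ satisfies
$$0\le\log\frac{s^2+\eta^2}{s^2}\le C\log\frac{s^2+\eta_0^2}{s^2+\eta^2}+o(1),$$
with $C$ independent of $\eta_0$. Indeed, if $s>\sqrt\eta$, the middle term is at most $\eta$. If $s\le\sqrt\eta$, it is $O(\log n)$, while the logarithm on the right is at least $(\gamma/8)\log n$.

Sum over the singular values and divide by $n$. By (L1) and Corollary 5.3, the right side tends to $C\log\Delta(\delta_T^*\delta_T+\eta_0^2)$. This tends to $0$ with $\eta_0$. Together with Corollary 5.3, this proves (7.4).

The two assertions about almost every $\lambda$ now follow from (4.4) and the triangular form of $M_n-\lambda$.

The eigenvalues of $M_n$ are uniformly bounded, so the functions $\frac1n\log|\det(M_n-\lambda)|$ are uniformly bounded in $L^2_{\rm loc}$. They therefore converge to $u$ in $L^1_{\rm loc}$, in probability. Applying the Laplacian gives weak convergence of the eigenvalue distribution to $\mu$.

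Finally, (F4) and compactness show that the new eigenvalues lie in any fixed neighbourhood of $\sigma(\widetilde M)$, with probability tending to one. Conversely, by Theorem 1.4 every disc centred at a point of $\sigma(\widetilde M)$ has positive $\mu$-measure. With probability tending to one it contains at least $cn$ eigenvalues, of which at most $\kappa$ are old. Covering the spectrum by finitely many small discs gives Hausdorff convergence. ∎

## 8. Examples

### 8.1. Example 1: why subspaces are needed

Let $H$ be a cycle, so that $T=\mathbb Z$, and let $(\widetilde Mf)(k)=f(k+1)+\frac14f(k-1)$. This operator is invertible. Every solution of $\widetilde Mf=0$ decays to the right, and no nonzero solution decays to the left. So $K_e=C_e$ for forward edges and $K_e=0$ for backward edges. No choice of one ratio per edge describes this.

Now suppose that $M$ is scalar and symmetric, with all $m_e\ne0$, and that $\widetilde M$ is invertible. By Green's identity, any two $\ell^2$ solutions on a half-tree have zero Wronskian. So $\dim K_e\le1$, and condition (a) forces equality. Thus in the setting of [AFH] the subspaces are always lines.

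### 8.2. Example 2: polynomials in permutations

Let $P=\sum_wa_w\otimes w$ be a matrix polynomial in the generators of a free group and their inverses. Take the sum over a finite set of reduced words that is closed under deleting the first letter. Introduce one unknown $f_w$ for each word, and write $(P-\lambda)f=0$ as
$$\sum_wa_wf_w-\lambda f_1=0,\qquad f_{gw}-gf_w=0 .$$
This is a local operator on a bouquet of loops, in which $\lambda$ enters a single diagonal block. Its vertex matrix is invertible whenever $a_1-\lambda$ is. Eliminating the unknowns $f_w$, $w\neq1$, shows that it has the same determinant and invertibility as $P-\lambda$, on the tree and on every lift.

The proofs in Sections 4–7 use only these properties and the affine dependence on $\lambda$. So Theorems 1.4 and 1.5 hold for $P$, evaluated at free Haar unitaries and at independent uniform permutations respectively.

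For a sum of $d$ permutations, this gives the oriented Kesten–McKay law in the permutation model; the uniform model is treated in [HH].

### 8.3. Example 3: non-backtracking operators

When $H$ is $K_4$ minus an edge, [AFH] plots a two-dimensional non-backtracking spectrum for $T$, and the eigenvalues of a random lift appear to fill it. Theorem 1.1 proves that they do. The non-backtracking random walk, which [AFH] mentions as a non-symmetric example, is also a local operator. Theorems 1.3–1.5 therefore apply to it.

## 9. Concluding Remarks and Further Questions

Our arguments use compactness and give no rate of convergence. We have not tried to optimize the exponent in Proposition 7.1. It would be interesting to have a local law for $\mu$, and to describe the singular part of $\mu$ on $\mathcal Z$.

The lifts here are built from permutations. Half-loops, which lift to random perfect matchings, are not covered.

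Two questions from [AFH] are not addressed. One asks for an invertibility criterion on trees that have no finite quotient. The other asks whether a boundary point of the spectrum carries a ratio system with $\alpha=1$. Theorem 3.2 gives a balanced subsheaf, or a subsheaf with $\chi>0$, at every point of the spectrum. We have not determined when the balanced structure at a boundary point can be taken to be pure.
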